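\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,parskip,enumerate}
\usepackage[margin=2.5cm]{geometry}
\usepackage[pdfborder={0 0 0}]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\bL}{\overline{\Lambda}}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[The supercritical self-avoiding walk]{Size exponent and tightness of the supercritical self-avoiding walk on the hexagonal lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A self-avoiding walk $\gamma$ crossing a hexagon of side $L$ of the hexagonal lattice is chosen with probability proportional to $x^{|\gamma|}$. When $x$ exceeds the inverse of the connective constant $\mu$, the walk is dense. It is predicted to have size exponent $1/2$ and to converge to a space-filling curve. We prove that, for every $x>1/\mu$, the diameter $R_t$ of a uniformly chosen piece of $t\leq L^2$ steps satisfies
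$$
c\sqrt t\leq \EE(R_t)\leq C\sqrt t,\qquad \PP(R_t\geq K\sqrt t)\leq C/K^2 .
$$
We also prove that the rescaled walks are tight as continuous curves. Every subsequential limit fills the hexagon and has a H\"older parametrization of each order smaller than $1/2$.
\end{abstract}

\section{Introduction}
We consider the following model. Let $\mathbb T$ be the triangular lattice, whose \textit{sites} are the points of $\mathbb Z^2$, two sites being joined by a \textit{bond} if they differ by $\pm(1,0)$, $\pm(0,1)$ or $\pm(1,-1)$. Its dual is the hexagonal lattice $\mathbb H$. Distances and diameters refer to the norm $|(i,j)|=\max\{|i|,|j|,|i+j|\}$, which gives the graph distance of $\mathbb T$. We write $B(y,r)$ and $S(y,r)$ for the sets of sites at distance at most $r$ and exactly $r$ from $y$. For $L\geq2$, put
$$
\Lambda=B(0,L),\qquad \bL=B(0,L+1),\qquad \partial=S(0,L+1).
$$
Divide the cycle $\partial$ into two arcs $\partial^+$ and $\partial^-$, each of at least $L$ sites, and let $a,b$ be the midpoints of the two bonds between them. Let $\Omega$ be the set of self-avoiding walks on $\mathbb H$ which go from $a$ to $b$ inside the convex hull of $\bL$. The vertices of $\gamma\in\Omega$ are denoted by $\gamma(1),\ldots,\gamma(|\gamma|)$. For $x>0$, define
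\begin{equation}\label{eq:measure}
\PP(\gamma):=\frac{x^{|\gamma|}}{\sum_{\gamma'\in\Omega}x^{|\gamma'|}},\qquad\gamma\in\Omega .
\end{equation}
The walk is \textit{supercritical} if $x>1/\mu$, where $\mu=\sqrt{2+\sqrt2}$ is the connective constant of $\mathbb H$ \cite{DCS}. This includes the uniform measure, $x=1$.

The supercritical walk is the standard model of a dense polymer in two dimensions. According to de Gennes \cite{dG}, Nienhuis \cite{Nie}, and Duplantier and Saleur \cite{DS}, such a polymer is compact at every scale: $t$ consecutive steps occupy a region of diameter $t^{1/2}$. Smirnov conjectured that the scaling limit of (\ref{eq:measure}) is the space-filling curve $\mathrm{SLE}_8$ for every $x>1/\mu$ \cite{Smi,DKY}. At the critical point the size exponent is $3/4$ instead; a proof for the diameter of walks of fixed length is given in the recent preprint \cite{OAI}.

Let us recall what has been proved in the supercritical regime. On the square lattice, a walk crossing a box has length of the order of the volume \cite{WG,Mad}. Duminil-Copin, Kozma and Yadin \cite{DKY} proved that it is space-filling in a weak sense, namely that it leaves only holes of logarithmic size. Much more is known for certain solvable variants. Hamiltonian cycles of the Manhattan lattice are contours of spanning trees \cite{Kas}, and the contour of the uniform spanning tree of $\mathbb Z^2$ converges to $\mathrm{SLE}_8$ \cite{LSW}.

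The results of \cite{WG,Mad,DKY} describe the set which the walk visits, but not the order of the visits. They are compatible with a walk which sweeps the domain row by row. Such a walk is locally ballistic and has no limit as a curve. In this paper we prove that the size exponent is $1/2$ in the whole supercritical phase. We also establish the compactness part of Smirnov's conjecture, that is, the existence of continuous space-filling subsequential limits. We do not identify these limits.

Let $M(r)$ be the largest number of edge-disjoint sub-walks of $\gamma$ having diameter at least $r$. Given $\gamma$, choose $s$ uniformly in $\{1,\ldots,|\gamma|\}$ and let $R_t$ be the diameter of $\{\gamma(i):s\leq i\leq\min(s+t,|\gamma|)\}$. Curves are compared in the uniform distance modulo increasing reparametrization.

\begin{theorem}\label{theo:1}
Let $x>1/\mu$. There exist $c,C\in(0,\infty)$, depending only on $x$, and $C_p<\infty$, depending only on $x$ and $p$, such that, for all $L\geq 2$, all $p,r,K\geq1$ and all integers $1\leq t\leq L^2$,
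\begin{gather}
\EE\big(M(r)^p\big)\leq C_p\,(L/r)^{2p},\label{eq:M}\\
c\sqrt t\leq\EE(R_t)\leq C\sqrt t,\qquad \PP(R_t\geq K\sqrt t)\leq C/K^2.\label{eq:R}
\end{gather}
Moreover, the laws of the curves $\gamma/L$ are tight. Almost surely, any subsequential limit as $L\to\infty$ visits every point of the hexagon $\{|\cdot|\leq1\}$ and admits an $\alpha$-H\"older parametrization for every $\alpha<1/2$.
\end{theorem}

The proof has two parts. We first single out some hexagons at which two strands of the walk can be reconnected. Given everything else, the walk is the contour of a weighted spanning tree of a random planar graph. A pattern argument in the manner of Kesten \cite{Kes} shows that a long channel between two strands is very unlikely to contain no such hexagon. Hence the vertices and the faces of the random graph are small. In the second part we show that this information alone controls the spanning tree. There we run Wilson's algorithm from finer and finer nets, an idea due to Schramm \cite{Sch}; see also \cite{ABNW} for the regularity of spanning trees of $\mathbb Z^2$. At no point do we need uniqueness or mixing of the infinite-volume measure.

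Some questions remain. To identify the limit with $\mathrm{SLE}_8$ along these lines, one would need to know that the random graph is homogeneous and isotropic at large scales. The tail bound in (\ref{eq:R}) gives the order of the moments of $R_t$ below the second, but only $\EE(R_t^2)\leq Ct\log(2t)$. Can the logarithm be removed? Finally, our local modifications use the geometry of $\mathbb T$, and we have not adapted them to the square lattice.

Section \ref{sect:Wilson} contains the definitions and the known results which we use. Theorem \ref{theo:1} is proved in Section \ref{sect:proof}.

\section{Spins, spanning trees and Wilson's algorithm}\label{sect:Wilson}
Give spin $+$ to the sites of $\bL$ lying on the same side of $\gamma$ as $\partial^+$, and spin $-$ to the others. This identifies $\Omega$ with the set of $\sigma\in\{+,-\}^{\bL}$ which equal $\pm$ on $\partial^\pm$ and for which the plus sites and the minus sites both form connected sets. The number of bonds with disagreeing spins is $|\gamma|+1$. A \textit{plus path} is a path of plus sites. A site $u$ \textit{separates} two other plus sites if every plus path between them contains $u$.

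The six neighbours of $u\in\Lambda$ form a cycle, which splits into maximal \textit{arcs} of constant spin.

\begin{definition}
\textit{A site of $\Lambda$ is simple if it has exactly two arcs, a saddle if it has exactly four, and a triple point if it has six.}
\end{definition}

Simple sites are familiar from digital topology \cite{Ros}. We use two facts, which also hold with the signs exchanged.
\begin{enumerate}[(F1)]
\item Flipping a simple site $u$ leads from $\Omega$ to $\Omega$, since a path through $u$ can be diverted along an arc. For the same reason, the flip does not affect whether a site outside $B(u,1)$ separates two given sites different from $u$.
\item Distinct plus arcs of a plus site $u$ are not joined by any plus path avoiding $u$. Indeed, the minus arcs between them are joined by a minus path, which closes through $u$ into a circuit with one of the two plus arcs on each side.
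\end{enumerate}

A \textit{blob} is a finite connected set of sites whose complement in $\mathbb T$ is connected. Its boundary is a self-avoiding polygon of $\mathbb H$, whose length we call the \textit{perimeter}. Let $p_n$ be the number of blobs of perimeter $n$ up to translation. Polygons and walks have the same growth rate,
\begin{equation}\label{eq:polygons}
\limsup_{n\to\infty}p_n^{1/n}=\mu .
\end{equation}
This is Hammersley's theorem \cite{Ham}; see \cite{Gri} for lattices other than $\mathbb Z^d$.

Let $G$ be a finite connected multigraph with positive conductances $c(e)$. Its \textit{random spanning tree} $T$ has law proportional to $\prod_{e\in T}c(e)$. The random walk on $G$ chooses its edges proportionally to $c(e)$. Once a root is fixed, the \textit{branch} of a vertex is its path to the root in $T$. The next theorem is due to Wilson \cite{Wil} and to Feder and Mihail \cite{FM}; see \cite[Chapters 4 and 10]{LP}.

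\begin{theorem}\label{theo:Wilson}
(i) Condition on the branches of a given set of vertices, and let $A$ be their union with the root. Then the branch of a vertex $z$, stopped when it meets $A$, is distributed as the loop-erasure of the random walk from $z$ stopped at $A$.

(ii) If $G'$ is obtained from $G$ by identifying a set of vertices, then the random spanning trees $T'$ of $G'$ and $T$ of $G$ can be coupled so that $T'\subset T$ as sets of edges.
\end{theorem}

Tightness will follow from a deterministic criterion \cite[Theorem 2.3]{AB}.

\begin{theorem}[Aizenman and Burchard, 1999]\label{theo:AB}
Suppose that, for every $\delta\in(0,1]$, a curve can be cut into at most $A\delta^{-\beta}$ consecutive pieces of diameter at most $\delta$, where $\beta\geq1$. Then, for every $\alpha<1/\beta$, it has an $\alpha$-H\"older parametrization by $[0,1]$ whose H\"older constant depends only on $A$, $\alpha$ and $\beta$.
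\end{theorem}

Finally, we record two properties of balls. The intersection of two balls is connected. Also,
\begin{equation}\label{eq:sphere}
S(v,s)\cap\bL\ \text{ is connected whenever } v\in\bL \text{ and } s\leq L/4 .
\end{equation}
Indeed, $\bL$ is defined by six linear inequalities. At most two of them fail somewhere on $S(v,s)$, and if two do, they are consecutive. Each removes from the hexagon $S(v,s)$ an arc containing the corresponding side, so the removed sites form a single arc.

\section{Proof of Theorem \ref{theo:1}}\label{sect:proof}
Fix $x>1/\mu$. The constants $c,C$ depend only on $x$, the constants $C_p$ also on $p$, and all may change from line to line. Our first lemma bounds the size of the holes. As in \cite{DKY}, the proof fills a hole with polygons.

\begin{lemma}\label{lemma:holes}
For all $y\in\bL$ and $r\geq1$,
$$
\PP\big(\sigma\text{ is constant on }B(y,r)\cap\bL\big)\leq Ce^{-cr^2}.
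$$
\end{lemma}

\begin{proof}
Give a blob the weight $x^{\text{perimeter}}$ and order the sites lexicographically. By (\ref{eq:polygons}) and the pigeonhole principle, we can fix $n$ and $v$ such that the blobs of perimeter $n$ with first site $0$ and last site $v$ have total weight at least $2x^{-2}$.

Put $v'=v+(2,0)$. For $0\leq i,j<k$, choose one of these blobs, translate it by $(2,3nj)+iv'$, and add the linking site $(1,3nj)+iv'$. Add also the column $\{0\}\times\{0,\ldots,3nk\}$. We call the resulting set a \textit{comb}. A linking site touches only the first site of the next blob and either the last site of the previous blob or two consecutive sites of the column. Parts with different $j$ do not touch. Thus a comb is a blob of perimeter $(n+2)k^2+O(k)$, contained in $B(0,C_1k)$ for some constant $C_1$. The combs have total weight at least $2^{k^2}e^{-Ck}$.

Say that there is an \textit{$m$-hole} at $y$ if $B(y,m)\subset\Lambda$ and $\sigma$ is constant on $B(y,m)$ but not on $B(y,m+1)$. We claim that this has probability at most $Ce^{-cm^2}$. Let $m$ be large and suppose that the ball is plus. Choose a minus site $u'\in S(y,m+1)$ and a neighbour $u\in S(y,m)$ of $u'$, where $u$ is a corner of its hexagon only if $u'$ is. Use coordinates centred at $y$ and rotated so that $u$ has first coordinate $-m$. Turn to minus a geodesic from $u$ to $y$, together with a comb with $k=\lfloor(m-1)/C_1\rfloor$.

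The minus sites are still connected. The new minus sites other than $u$ form a blob in $B(y,m-1)$, and every plus neighbour of $u$ belongs or is adjacent to the connected plus set $S(y,m)\setminus\{u\}$. So the plus sites are still connected as well. The configurations obtained in this way have total probability at least $2^{k^2}e^{-Cm}\PP(\sigma)$, and each of them determines $\sigma$. This proves the claim.

Now let $r$ be large, and let $R\geq r$ be the largest radius for which $\sigma$ is constant on $B(y,R)\cap\bL$. Put $m=\lfloor R/8\rfloor$. The connected set $B(y,2R)\cap B(0,L-m)$ contains a site whose $m$-ball has constant spin $\sigma(y)$. It also contains a site whose $(m+1)$-ball contains the opposite spin. Along a path from the first to the second there is an $m$-hole. The probability in the lemma is therefore at most $\sum_{R\geq r}CR^2e^{-cR^2}$.
\end{proof}

We now define the spanning tree. Enlarge the probability space by independent fair bits $(\eta(u))_{u\in\bL}$. A \textit{switch} is a saddle $u$ such that $\eta(u)=1$ and $\eta$ vanishes on the six neighbours of $u$. No two switches are adjacent, and flipping a switch does not change the set of switches. The \textit{frame} consists of $\eta$, the set of switches, and the spins of all the other sites.

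A \textit{plus cell} is a connected component of the set of plus sites of $\bL$ which are not switches. The plus cell containing $\partial^+$ is denoted by $o$. Let $G^+$ be the multigraph whose vertices are the plus cells and whose edges are the switches, each switch joining the cells which contain its two plus arcs. A switch $e$ with $n_e\in\{2,3,4\}$ plus neighbours gets the conductance $c(e)=x^{6-2n_e}$. Minus cells and $G^-$ are defined in the same way. Both graphs are determined by the frame.

\begin{lemma}\label{lemma:tree}
Given the frame, the set $T$ of plus switches is the random spanning tree of $G^+$. Moreover, the minimal edge cuts of $G^+$ are the cycles of $G^-$.
\end{lemma}

\begin{proof}
If $\sigma\in\Omega$, then $T$ connects $G^+$, and by (F2) it has no cycle. Conversely, take a frame which arises from some $\sigma\in\Omega$, and let the plus switches form any spanning tree of $G^+$. Then the plus set is connected. Its Euler characteristic, the number of sites minus bonds plus triangles, equals the number of its components minus the number of finite components of its complement. Turning a switch to plus changes it by $1-n_e+(n_e-2)=-1$. All spanning trees have the same size, so the Euler characteristic is the same as for $\sigma$, namely $1$. Hence every minus site is connected to $\partial^-$, and the configuration is in $\Omega$.

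Turning $e$ to plus multiplies the weight by $c(e)$, which proves the first statement. By symmetry, the spanning trees of $G^-$ are exactly the complements of those of $G^+$. The two graphs thus have dual cycle matroids, which is the second statement.
\end{proof}

Next we show that cells are small. If $y\in\bL$ is not a switch, let $\mathcal C(y,r)$ be the component of $y$ in the intersection of its cell with $B(y,r)$, and put
$$
D(y):=\min\{r\geq1:\ \mathcal C(y,r)\text{ is the whole cell of $y$ or meets }\partial\}.
$$
If $y$ is a switch, put $D(y)=0$. The following is our pattern estimate.

\begin{lemma}\label{lemma:cells}
For all $y\in\bL$ and $r\geq1$, we have $\PP(D(y)>r)\leq Ce^{-c(\log r)^2}$.
\end{lemma}

\begin{proof}
Let $r$ be a large integer and $m=\lfloor\varepsilon\log r\rfloor$, where $\varepsilon>0$ will be chosen at the end. By symmetry, we may assume that $y$ is plus. If $D(y)>r$, then $\mathcal C:=\mathcal C(y,r)$ avoids $\partial$ and meets $S(y,r)$. Fix $y'\in S(y,r)$. Let $E$ be the event that $y$ is plus, $D(y)>r$, $y'\in\mathcal C$, and every site of $B(y,r)\cap\bL$ is within distance $m$ of a minus site. By Lemma \ref{lemma:holes} and a union bound, it suffices to prove that $\PP(E)\leq e^{-c(\log r)^2}$.

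On $E$, no switch separates $y$ from $y'$. We will find many local modifications, each of which creates such a switch. In this proof, the sites outside $\bL$ count as minus. Let $\mathcal C^*$ be the union of $\mathcal C$ and the plus switches adjacent to it. Both sets always refer to the unmodified configuration, and $\mathcal C^*\subset\Lambda$. Since switches are not adjacent,
\begin{equation}\label{eq:closure}
\text{a plus site adjacent to two adjacent sites of $\mathcal C^*\cap B(y,r-1)$ is in $\mathcal C^*$.}
\end{equation}

\textit{Step 1: short cuts.} Call a closed walk on $\mathbb T$ avoiding $y,y'$ \textit{odd} if its winding numbers around $y$ and $y'$ have different parity. An odd closed walk meets every path from $y$ to $y'$. In particular, no closed minus walk is odd. A \textit{cut of length $k$} is a walk $(c_0,\ldots,c_{k+1})$ avoiding $y,y'$, with minus end-points, which becomes odd when closed by a minus path. The choice of this path is irrelevant. Parity is additive under concatenation. It is unchanged when we erase a backtracking step, or move the walk across a triangle of which $y$ and $y'$ are not vertices. If an inner site of a cut is minus, then one of the two parts into which it divides the walk is a shorter cut.

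Let $r/4\leq s\leq r/2$. The cycle $S(y,s)$ is odd. Join each of its sites to a nearest minus site by a geodesic, which has length at most $m$. Each bond of the cycle, with the two geodesics at its ends, gives a walk with minus end-points. By additivity, one of these walks is a cut.

Among the cuts whose inner sites form a consecutive part of the inner sites of this one, choose a shortest, and call it $\kappa_s=(c_0,\ldots,c_{k+1})$. Then $k\leq2m$ and all the inner sites are plus. No $c_i$ with $1<i<k$ has a minus neighbour $w$, for otherwise $(c_0,\ldots,c_i,w)$ or $(w,c_i,\ldots,c_{k+1})$ would be a shorter cut. So only $c_1$ and $c_k$ can be switches. Since $\mathcal C$ joins $y$ to $y'$, some inner site is in $\mathcal C$. Hence all of them are in $\mathcal C^*$.

\textit{Step 2: shortening a cut.} Consider a cut of length $k\geq2$ whose inner sites are plus and lie in $\mathcal C^*$. List the neighbours of $c_2$ cyclically as $p_0=c_1,p_1,\ldots,p_5$. At stage $i$, starting from $i=0$, we have a cut $(e,p_i,c_2,\ldots,c_{k+1})$ in which $p_i$ is a plus site of $\mathcal C^*$. We follow the first rule which applies.
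\begin{enumerate}[(a)]
\item If $p_i=c_3$, erase the backtracking step. This gives a shorter cut.
\item If $p_i$ is simple, flip it. Then $(p_i,c_2,\ldots,c_{k+1})$ is a shorter cut.
\item If some $w\in\{p_{i-1},p_{i+1}\}$ is minus, then $(e,p_i,w)$ or $(w,c_2,\ldots,c_{k+1})$ is a shorter cut.
\item Otherwise $p_{i-1},c_2,p_{i+1}$ are plus and the other three neighbours of $p_i$ read $-,+,-$. Let $e'$ be the one among those three which is adjacent to $p_{i+1}$. Either $(e,p_i,e')$ is a shorter cut, or $(e',p_{i+1},c_2,\ldots,c_{k+1})$ is a cut. In the second case we pass to stage $i+1$, noting that $p_{i+1}\in\mathcal C^*$ by (\ref{eq:closure}).
\end{enumerate}
Since $c_3$ is one of the $p_i$, we obtain a shorter cut by stage $5$. If it has a minus inner site, we shorten it as in Step 1. Repeating this procedure, we turn $\kappa_s$ into a cut of length one, with inner site $u\in\mathcal C^*$. Then $u$ separates $y$ from $y'$. Only simple sites of $\mathcal C^*$ have been flipped. These sites and $u$ lie within distance $1$ of $\kappa_s$. By (\ref{eq:closure}), diverting a path at each flip shows that $y$ and $y'$ are still joined by a plus path in $\mathcal C^*$. Thus every site which separates them is in $\Lambda$.

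\textit{Step 3: creating a switch.} A separating site is a saddle or a triple point. Suppose that $u$ is a triple point. By (F2), its three plus neighbours lie in different components of the plus set with $u$ removed. Let $u_1$ be the neighbour in the component of $y$, and $u_2$ the one in the component of $y'$. Then $u_2$ also separates $y$ from $y'$.

If $u_2$ is a triple point too, let $w$ be the common neighbour of $u$ and $u_2$ which is not adjacent to $u_1$. This minus site has four consecutive plus neighbours: the third plus neighbour of $u$, then $u$, then $u_2$, then another plus neighbour of $u_2$. A site of $\partial^-$ has at most three plus neighbours, so $w\in\Lambda$. Since the minus set is connected, $w$ is simple. Flipping $w$ turns $u$ into a saddle and does not affect the component of $u_1$, so $u$ still separates $y$ from $y'$.

In all cases we have a separating saddle. We make it a switch by resetting $\eta$ at seven sites. The whole modification takes place within distance $3$ of $\kappa_s$ and, by (F1), it leads to a configuration in $\Omega$.

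\textit{Step 4: counting.} Take $q=\lfloor r/(40m)\rfloor$ values of $s$ at mutual distance at least $10m$. For each $(\sigma,\eta)\in E$, fix the $q$ corresponding modifications. Performing any $m$ of them gives $\binom qm$ distinct images, each of probability at least $e^{-Cm^2}\PP(\sigma,\eta)$.

By (F1), an image has a switch separating $y$ from $y'$ near each of the $m$ chosen cuts, and has none at distance more than $4$ from all of them. It therefore has at most $Cm^2$ separating switches. To recover $(\sigma,\eta)$ from the image, it is enough to specify $m$ of these switches and, for each of them, the cut next to it and the old spins and bits around that cut. This leaves at most $e^{Cm^2}$ possibilities. Hence, for some $C_2$ independent of $\varepsilon$,
$$
\PP(E)\leq e^{C_2m^2}\binom qm^{-1}\leq\Big(\frac{m\,e^{C_2m}}q\Big)^m .
$$
With $\varepsilon=1/(4C_2)$ and $r$ large, the right-hand side is at most $r^{-m/2}$.
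\end{proof}

For $u\in\bL$, put $\ell(u):=3+\max\{D(v):v\in B(u,1)\cap\bL\}$. This is a function of the frame, and Lemma \ref{lemma:cells} gives
\begin{equation}\label{eq:moments}
\EE\big(\ell(u)^p\big)\leq C_p .
\end{equation}
A cell which avoids $\partial$ and meets $B(u,1)$ is contained in $B(u,\ell(u))$. The next lemma says that $G^+$ can follow any path of the lattice.

\begin{lemma}\label{lemma:follow}
Let $\pi$ be a path in $\bL$ whose end-points are within distance $1$ of the plus cells $z$ and $z'$, respectively. Then $z$ and $z'$ are joined in $G^+$ by a path all of whose edges $e$ satisfy $\dist(e,\pi)\leq\ell(e)$.
\end{lemma}

\begin{proof}
Otherwise some minimal edge cut between $z$ and $z'$ consists of edges with $\dist(e,\pi)>\ell(e)$. By Lemma \ref{lemma:tree}, it is a cycle of $G^-$. We draw this cycle as a closed walk on $\mathbb T$, which traverses each of its switches from one minus arc to the other. Two consecutive switches are joined inside their common minus cell if this cell avoids $\partial$. If it does not, we join each of them to $\partial^-$ by the path given by the definition of $D$, and connect the two paths outside $\bL$.

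The sites of this closed walk in $\bL$ are at distance more than $1$ from $\pi$. Thus $\pi$, extended by one step at each end, joins $z$ to $z'$ without meeting it. On the other hand, a simple path of $G^+$ from $z$ to $z'$ uses an odd number of edges of the cut. When drawn through plus cells and switches, it crosses the closed walk transversally at these switches and meets it nowhere else. So the closed walk separates $z$ from $z'$, a contradiction.
\end{proof}

Let $N^\pm(y,r)$ be the number of connected components of $\{u\in B(y,7r)\cap\bL:\sigma(u)=\pm\}$ which meet $B(y,r)$.

\begin{lemma}\label{lemma:components}
For all $y\in\bL$, $1\leq r\leq L$ and $p\geq1$, we have $\EE(N^\pm(y,r)^p)\leq C_p$.
\end{lemma}

\begin{proof}
We treat $N^+$, and ``cell'' means ``plus cell''. Since $N^+\leq Cr^2$, it suffices to find $K_0$ such that, for all $p$,
\begin{equation}\label{eq:goal}
\PP(N^+>CK^2)\leq C_pK^{-p},\qquad K_0\leq K\leq\sqrt r .
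\end{equation}
Throughout, $K_0$ is taken large enough. Let $k_j=2^jK$ for $0\leq j\leq J$, where $J$ is the first index with $k_J\geq\sqrt r$. We use three length scales,
$$
\rho_j=\lceil r/k_j\rceil,\qquad w_j=rk_j^{-1/2},\qquad d_j=rk_j^{-1/4}.
$$
Each of $r^{1/4},\rho_j,w_j,d_j,r$ is much smaller than the next. Call the frame \textit{good} if the following hold.
\begin{enumerate}[(G1)]
\item $\ell(u)\leq(r+|u-y|)^{1/4}$ for all $u\in\bL$.
\item Every site of $B(y,4r)\cap\bL$ is within distance $r^{1/4}$ of a cell.
\item $\sum_{u\in B(v,3\rho_j)\cap\bL}\ell(u)^2\leq k_j^{1/8}\rho_j^2$ for all $j\leq J$ and $v\in B(y,5r)$.
\end{enumerate}
By (\ref{eq:moments}) and Lemma \ref{lemma:holes}, (G1) and (G2) fail with probability at most $C_pr^{-p}$. Each ball in (G3) lies in one of $Ck_j^2$ fixed balls of radius $4\rho_j$. By the inequalities of Minkowski and Markov, (G3) fails with probability at most $C_p\sum_jk_j^{2-p/8}$. As $p$ is arbitrary, we may fix a good frame from now on.

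\textit{Step 1: a hitting estimate.} Fix $j$ and drop it from the notation. Let $v\in B(y,3r)$ belong to a cell $z$. Say that a set $A\ni o$ of cells is \textit{dense at $v$} if $S(v',s)\cap\bL$ comes within distance $1$ of a cell of $A$ for all $v'\in B(v,w)\cap\bL$ and all integers $\rho<s\leq2\rho$. Let $h(z')$ be the probability that the random walk on $G^+$ from $z'$ reaches a cell disjoint from $B(v,4w)$ strictly before it hits $A$. We claim that
\begin{equation}\label{eq:half}
A\text{ is dense at }v\quad\Longrightarrow\quad h(z)\leq1/2 .
\end{equation}

Let $\varphi(z')$ be $3-\dist(v,z')/w$ truncated to $[0,1]$, and put $f=\varphi h$. For an edge $e$ with ends $z',z''$, write $\nabla_ef=f(z')-f(z'')$. Then
$$
(\nabla_ef)^2=\nabla_eh\,\nabla_e(\varphi^2h)+h(z')h(z'')(\nabla_e\varphi)^2 .
$$
Multiply by $c(e)$ and sum over $e$. The first term on the right sums to zero, since $h$ is harmonic on the support of $\varphi^2h$. The second term is non-zero only if $z',z''\neq o$ and $e\in B(v,4w)$, and in that case $|\nabla_e\varphi|\leq2\ell(e)/w$. The conductances are bounded above and below, so (G3) gives
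\begin{equation}\label{eq:upper}
\sum_e(\nabla_ef)^2\leq Cw^{-2}\sum_{e\in B(v,4w)}\ell(e)^2\leq Ck^{1/8}.
\end{equation}

Suppose that $\delta:=h(z)>0$. By the maximum principle, there is a path $\Gamma$ in $G^+$, along which $h\geq\delta$, from $z$ to a cell disjoint from $B(v,4w)$. Its cells and switches form a connected set of sites. Choose in this set sites $v_i$ with $|v_i-v|=8\rho i$, for $1\leq i\leq w/(8\rho)$.

Let $\rho<s\leq2\rho$. The set $S(v_i,s)\cap\bL$ is connected by (\ref{eq:sphere}). It comes within distance $1$ of a cell of $\Gamma$, on which $f\geq\delta$, and of a cell of $A$, on which $f=0$. By Lemma \ref{lemma:follow}, the sum of $|\nabla_ef|$ over the edges with $\big||e-v_i|-s\big|\leq\ell(e)$ is at least $\delta$. By (G1), these edges lie in $B(v_i,3\rho)$. Each of them occurs for at most $3\ell(e)$ values of $s$. Summing over $s$ and using the Cauchy--Schwarz inequality and (G3), we get
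$$
\rho\,\delta\leq3\sum_{e\in B(v_i,3\rho)}\ell(e)|\nabla_ef|\leq3k^{1/16}\rho\,\Big(\sum_{e\in B(v_i,3\rho)}(\nabla_ef)^2\Big)^{1/2}.
$$
The balls $B(v_i,3\rho)$ are disjoint and there are at least $ck^{1/2}$ of them. Hence $\sum_e(\nabla_ef)^2\geq c\delta^2k^{3/8}$. Together with (\ref{eq:upper}), this gives $\delta^2\leq Ck^{-1/4}$, and (\ref{eq:half}) follows.

\textit{Step 2: Wilson's algorithm.} Call a cell other than $o$ \textit{far} if it is disjoint from $B(y,5r)$. Identify $o$ and all the far cells to a single root, and let $T'$ be the random spanning tree of the resulting graph. By Lemma \ref{lemma:tree} and Theorem \ref{theo:Wilson}(ii), we may assume that $T'\subset T$.

Put $r_j=2r+2\sum_{i=j}^Jd_i$ for $0\leq j\leq J+1$, so that $r_j\leq3r$. By (G2), for $j\leq J$ we can choose a set $\mathcal N_j$ of at most $Ck_j^2$ cells, all meeting $B(y,r_j+r^{1/4})$, such that every site of $B(y,r_j)\cap\bL$ is within distance $\rho_j$ of one of them. Let $\mathcal N_{J+1}$ be the set of all cells meeting $B(y,r+1)$. Then $|\mathcal N_{j+1}|\leq Ck_j^4$ for every $j\leq J$.

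Let $A_j$ consist of $o$, the far cells, and the cells on the branches of $\mathcal N_0\cup\dots\cup\mathcal N_j$. The cells and switches of the branch of an element of $\mathcal N_j$ form a connected set which contains a far cell or $\partial^+$. This set has diameter larger than $4\rho_j$. Thus $A_j$ is dense, at scale $j$, at every site of $B(y,r_j-w_j)$ belonging to a cell.

Start a random walk from a cell of $\mathcal N_{j+1}$ and apply (\ref{eq:half}) repeatedly, using the strong Markov property. In each round the walk either hits $A_j$, which has probability at least $1/2$, or moves by at most $5w_j$. Since $r_j-r_{j+1}=2d_j$, the estimate remains applicable for at least $\lfloor d_j/(5w_j)\rfloor\geq ck_j^{1/4}$ rounds. No far cell is reached during these rounds. So the walk enters $A_j$ at a far cell with probability at most $2^{-ck_j^{1/4}}$. By Theorem \ref{theo:Wilson}(i), outside an event of probability at most
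$$
\sum_{j=0}^JCk_j^4\,2^{-ck_j^{1/4}}\leq C_pK^{-p},
$$
there is no $j\leq J$ for which a branch from $\mathcal N_{j+1}$ enters $A_j$ at a far cell.

In that case every cell of $\mathcal N_{J+1}$ is joined to $o$ or to a cell of $\mathcal N_0$ by a path of $T'$ which avoids the far cells. The switches of this path are plus, because $T'\subset T$. These switches and the cells of the path other than $o$ lie in $B(y,6r)$. By (G1), every site of $o\cap B(y,6r+1)$ is joined to $\partial^+$ by a plus path in $B(y,7r)$. Finally, $\partial^+\cap B(y,7r)$ has at most seven components. Hence $N^+\leq|\mathcal N_0|+7$, which proves (\ref{eq:goal}).
\end{proof}

We can now prove Theorem \ref{theo:1}, beginning with (\ref{eq:M}). Since $M(r)\leq CL^2$, and $M(r)=0$ for $r>2L+2$, we may assume that $100\leq r\leq2L+2$. Put $r'=\lfloor r/20\rfloor$. Choose a set $Y\subset\bL$ of at most $C(L/r)^2$ sites such that every bond of $\bL$ lies in $B(y,r')$ for some $y\in Y$.

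For $y\in Y$, let $Q$ be the intersection of the convex hulls of $B(y,7r')$ and $\bL$. The components of $\gamma\cap Q$ are disjoint cross-cuts of $Q$. They are the edges of a tree whose vertices are the components of $Q\setminus\gamma$. If a cross-cut traverses a bond in $B(y,r')$, then both adjacent components contain a site of $B(y,r')$. At most $N^+(y,r')+N^-(y,r')$ components do so, and therefore there are at most that many such cross-cuts. A sub-walk of diameter at least $r$ which traverses a bond in $B(y,r')$ must leave $Q$, so it contains an end of one of them. Consequently,
$$
M(r)\leq2\sum_{y\in Y}\big(N^+(y,r')+N^-(y,r')\big).
$$
Lemma \ref{lemma:components} and Minkowski's inequality give (\ref{eq:M}).

We turn to (\ref{eq:R}). If $|\gamma|\leq cL^2/m^2$ with $c$ small, then $\sigma$ is constant on $B(y,m)\cap\bL$ for at least half of the sites $y\in\bL$. By Lemma \ref{lemma:holes} and Markov's inequality, this has probability at most $Ce^{-cm^2}$. Hence
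\begin{equation}\label{eq:length}
\EE\big((L^2/|\gamma|)^2\big)\leq C .
\end{equation}
Any $n\geq2$ distinct vertices of $\mathbb H$ span a diameter of at least $c\sqrt n$. By (\ref{eq:length}), we have $|\gamma|-s\geq cL^2$ with probability bounded away from zero. This gives $\EE(R_t)\geq c\sqrt t$.

For the upper bound, consider the values of $s$ for which $R_t\geq K\sqrt t$. We can select at least a fraction $1/t$ of them at mutual distance at least $t$, and the corresponding sub-walks are edge-disjoint. So there are at most $tM(K\sqrt t)$ such values. By the Cauchy--Schwarz inequality, (\ref{eq:M}) and (\ref{eq:length}),
$$
\PP(R_t\geq K\sqrt t)\leq\EE\Big(\frac{tM(K\sqrt t)}{|\gamma|}\Big)\leq C\,t\cdot\frac{L^2}{K^2t}\cdot\frac1{L^2}=\frac C{K^2}.
$$
Integrating over $K$ completes the proof of (\ref{eq:R}).

It remains to prove the statements on the scaling limit. Let $n(\delta)$ be the least number of consecutive pieces of diameter at most $\delta$ into which $\gamma/L$ can be cut. Cutting greedily shows that $n(\delta)\leq M(\delta L/2)+3$ when $\delta\geq2/L$. For smaller $\delta$, we have $n(\delta)\leq CL/\delta\leq C\delta^{-2}$. By (\ref{eq:M}), for every $\beta>2$,
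$$
\sup_L\ \EE\Big(\sup_{0<\delta\leq1}\delta^\beta n(\delta)\Big)\leq\sup_L\ \sum_{i\geq0}2^{-\beta i}\,\EE\big(n(2^{-i-1})\big)<\infty .
$$
By Theorem \ref{theo:AB}, for each $\alpha<1/2$ the curves $\gamma/L$ have $\alpha$-H\"older parametrizations whose constants are tight. The curves in a fixed compact set which admit such a parametrization with a given constant form a compact set, by the Arzel\`a--Ascoli theorem. This proves tightness and the H\"older property of the limits. Finally, by Lemma \ref{lemma:holes}, with probability tending to one every site of $\bL$ is within distance $C\sqrt{\log L}$ of $\gamma$. Thus every subsequential limit fills the hexagon, and the proof is complete.

\end{document}
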